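\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,latexsym}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\map}{\mathop{\rm map}\nolimits}
\newcommand{\id}{{\rm id}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\Pf}{\smallskip\noindent{\sl Proof. }}
\newcommand{\Fp}{\hfill$\Box$\par\bigskip}

\begin{document}
\title{On localizations of spaces with given Postnikov section}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A map of spaces $f:X\to Y$ is a {\it localization} if it induces a weak equivalence $\map(Y,Y)\to\map(X,Y)$. A basic problem, raised by Farjoun's work, is to decide what $X$ and $Y$ must then have in common. We show that almost every map, in the sense of Baire category, between connected spaces whose homotopy groups are finite $p$-groups is a localization. Hence every map of nilpotent spaces with finite homotopy groups agrees with a localization in any given range of dimensions. We also determine the Postnikov sections of the $p$-primary localizations of simply connected spaces, and show that a single space produces all of them. In particular, a simply connected space can have a nilpotent localization with fundamental group $\Z/2$. The proof rests on a rigidity theorem: almost every space with finite $p$-groups as homotopy groups has no self-maps, even up to higher homotopies, other than the constants and the identity.
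\end{abstract}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
Groups with very few endomorphisms lie behind many constructions of unexpected localizations. G\"obel--Rodr\'{\i}guez--Shelah \cite{GRS02} and G\"obel--Shelah \cite{GS02} obtained arbitrarily large localizations of non-abelian finite simple groups in this way. Flores and Rodr\'{\i}guez \cite{FR18} used the simple, complete, co-hopfian groups of Ol'shanskii \cite{Ol91} and Obraztsov \cite{Ob96} to prescribe the center of a localization of a quasi-simple group. With groups of the same kind, Ivanov and Kadantsev \cite{IK26} recently found a non-nilpotent localization of a finite $p$-group. Here we construct spaces which play the part of these groups in homotopy theory, and we use them to prescribe a whole Postnikov section of a localization, see Theorem~\ref{main}.

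We first recall the problem. Bousfield and Farjoun attach to every map $\phi$ an idempotent functor $L_\phi$ on spaces \cite{Far96}. Localization at a prime, Postnikov sections, homological localizations and the plus-construction are examples. The maps of the form $X\to L_\phi X$ are exactly the localizations in the sense of the abstract, and a localization $f:X\to Y$ satisfies $Y\simeq L_fX$. Much of the theory asks which properties pass from $X$ to $L_\phi X$ for all $\phi$; see the survey \cite{Cas00}. Being an $H$-space, a loop space or a generalized Eilenberg--Mac Lane space are such properties \cite{Far96}. The best known test case is Farjoun's question whether simple connectivity is another one (see \cite{Tai98,Cas00}). It is preserved by nullifications, and also by homological localizations, as Casacuberta and Scherer \cite{CS00} proved.

The closest precedent for our results is Neisendorfer's theorem \cite{Ne95}. By Miller's solution of the Sullivan conjecture \cite{Mi84}, a $2$-connected finite complex is recovered, up to $p$-completion, as the $B\Z/p$-nullification of any of its connected covers. The same argument applies to other maps to a $p$-completed finite complex whose fibre is a \emph{connected} $p$-torsion Postnikov piece. This already gives great freedom in the higher homotopy groups of a localization. However, nullifications are surjective on fundamental groups, so the argument does not reach covering maps, which are the central case below.

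Fix a prime $p$. We call a space \emph{$p$-primary} if it is connected, its fundamental group is finite, and its higher homotopy groups are finite $p$-groups. A map $X\to Y$ of $p$-primary spaces is \emph{admissible} if every homomorphism from $\pi_1X$ or $\pi_1Y$ to $\pi_1Y$ which kills all $p$-elements is trivial. This is automatic if both groups are generated by $p$-elements, for instance if they are $p$-groups. Let two spaces, or two maps, be close when they have equivalent Postnikov sections $P_n$ for a large $n$. Then the $p$-primary spaces and the admissible maps form complete metric spaces, and we say that \emph{almost every} point has a property if all points of a dense $G_\delta$ have it. We will prove the following:
\begin{itemize}
\item[(a)] Almost every $p$-primary space $Y$ is rigid (Definition~\ref{rigid}). If $\pi_1Y$ is generated by $p$-elements, this implies $\map(Y,Y)\simeq Y\sqcup\{\id\}$.
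\item[(b)] Almost every admissible map is a localization.
\item[(c)] For almost every $p$-primary space $X$, every admissible map $X\to W$ with $W\simeq P_nW$ lifts to a localization $X\to Y$ with $P_nY\simeq W$.
\end{itemize}

By (b), no obstruction to being a localization can be seen in a finite range of dimensions. Putting the primes together gives the next statement.

\begin{corollary}\label{nilp}
Let $f$ be any map of connected nilpotent spaces with finite homotopy groups, and let $n\ge1$. There is a localization $f'$ between spaces of the same kind such that $P_nf'\simeq P_nf$.
\end{corollary}

Thus every homomorphism of finite nilpotent groups is induced on $\pi_1$ by a localization. In particular Farjoun's question has a negative answer even when the localization is required to be nilpotent, and localizations need not preserve the vanishing of $H_1(-;\Z)$. From (c) we obtain an exact description of what can happen to simply connected spaces at one prime.

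\begin{corollary}\label{class}
For every $m\geq1$ there is an $m$-connected $p$-primary space $X$ such that the following conditions are equivalent, for all $n\ge1$ and all $p$-primary spaces $W\simeq P_nW$.
\begin{enumerate}
\item[(1)] Some simply connected space has a $p$-primary localization $Y$ with $P_nY\simeq W$.
\item[(2)] The space $X$ has a $p$-primary localization $Y$ with $P_nY\simeq W$.
\item[(3)] Every endomorphism of $\pi_1W$ which kills all $p$-elements is trivial.
\end{enumerate}
\end{corollary}

Most of the work goes into (a). Rational spaces with few homotopy classes of self-maps were constructed in \cite{AL00,CV14}, but we need control of the entire mapping space, including the component of the constant maps. Section~2 shows how rigid spaces give localizations. In Section~3 we detect the self-maps of a Postnikov piece on the classifying space of a finite group. In Section~4 we enlarge this group to a virtually free group and show, by Lannes' theory, that a suitable $p$-completion leaves it no room to move. In Section~5 these groups are used to remove unwanted self-maps by changing a space only in high dimensions. We do this infinitely often, and in between we make the space look like a finite complex over long ranges of dimensions.

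%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Rigid spaces and localizations}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
Maps act on the left. Equivalence means weak equivalence, and fibres, pullbacks and limits of spaces are homotopical. Homology and cohomology have coefficients in $\F_p$ unless others are shown. We write $\map(X,Y)$ for the space of unpointed maps, $\map(X,Y)_f$ for the component of $f$, and $c$ for a constant map. The space $Y$ is \emph{$X$-null} if the inclusion of the constants $Y\to\map(X,Y)$ is an equivalence. For connected spaces this says that the pointed mapping space $\map_*(X,Y)$ is contractible. Completion is that of Bousfield--Kan \cite{BK72}.

A space $W$ is \emph{$n$-truncated} if $W\simeq P_nW$. It is \emph{$\pi$-finite} if it is $n$-truncated for some $n$, and $\pi_0W$ and all its homotopy groups are finite. A space has \emph{finite type} if it is equivalent to a complex with finitely many cells in each dimension. Connected spaces with finite homotopy groups have finite type. If $X$ has finite type and $W$ is $\pi$-finite, then $\map(X,W)$ is $\pi$-finite. So for $p$-primary $X$ and $Y$ the space $\map(X,Y)\simeq\lim_n\map(P_nX,P_nY)$ is covered by the next lemma.

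\begin{lemma}\label{towers}
Let $(M_n)$ and $(M'_n)$ be towers of $\pi$-finite spaces with limits $M$ and $M'$.
\begin{itemize}
\item[(a)] We have $\pi_tM=\lim\pi_tM_n$ for all $t\ge0$ and all base points. Given $n$ and a base point of $M$, the images of $\pi_tM$ and $\pi_tM_N$ in $\pi_tM_n$ agree for all $t\geq0$ once $N$ is large.
\item[(b)] A map of towers $u_n:M_n\to M'_n$ induces an equivalence $M\to M'$ if and only if for every $n$ there is $N\ge n$ such that all $x\in M'_N$ satisfy:

$(*)$ the fibre of $u_n$ over the image of $x$ is non-empty, and the map to it from the fibre of $u_N$ over $x$ is constant on $\pi_0$ and trivial on all homotopy groups.
\end{itemize}
\end{lemma}
\Pf Part (a) follows from the Milnor sequence \cite[IX.3]{BK72}, since towers of finite sets satisfy the Mittag-Leffler condition. For (b), the fibre of $M\to M'$ over a point $(x_n)$ is the limit of the $\pi$-finite fibres over the $x_n$. By (a) it is contractible if and only if for every $n$ some $x_N$ satisfies $(*)$. This proves sufficiency. If for some $n$ no $N$ works, the components of the $M'_N$ on which $(*)$ fails form a tower of non-empty finite sets. An element of its limit gives a point of $M'$ whose fibre is not contractible. \Fp

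We recall Zabrodsky's lemma, see \cite[\S9]{Mi84} and \cite[\S3]{Dw96}.

\begin{lemma}\label{zab}
Let $F\to E\to B$ be a fibration of connected spaces and $Y$ a connected space such that $Y\to\map(F,Y)_c$ is an equivalence. Then $\map(B,Y)\to\map(E,Y)$ is an equivalence onto the components of the maps which are null-homotopic on $F$. \hfill$\Box$
\end{lemma}

We say that a map out of $BH$ is \emph{null on} a subgroup $L$ if its restriction to $BL$ is null-homotopic. The following facts are known, see \cite[Theorem 1.4]{Dw96} and \cite[\S7]{DW94}. We include the argument.

\begin{lemma}\label{null}
Let $S$ be a simply connected $p$-complete space such that $S\to\map(B\Z/p,S)_c$ is an equivalence. Let $H$ be a finite group and $\psi:BH\to S$ a map.
\begin{itemize}
\item[(a)] The map $S\to\map(BH,S)_c$ is an equivalence.
\item[(b)] If $\psi$ is null on a Sylow $p$-subgroup, then it is null on $H$.
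\item[(c)] If $H$ is a $p$-group generated by subgroups on which $\psi$ is null, then $\psi$ is null on $H$.
\end{itemize}
\end{lemma}
\Pf For $p$-groups, (a) follows by induction from Lemma~\ref{zab}, dividing by a central subgroup of order $p$. In general let $P$ be a Sylow $p$-subgroup, and let $E$ be the nerve of the groupoid with object set $H/P$ and exactly one arrow between any two objects. It is $P$-equivariantly contractible, so $E/P$ is contractible and, by transfer, $E/H$ is $\F_p$-acyclic. Now $BH\simeq E_{hH}$ is the homotopy colimit, over the simplices of $E/H$, of the classifying spaces of the stabilizers. These are conjugate to subgroups of $P$, and $P$ is one of them. Hence the maps $BH\to S$ which are null on $P$ form a space equivalent to $\map(E/H,S)\simeq S$. This gives (a) and (b).

For (c), call a subgroup null if $\psi$ is null on it. Suppose that $L$ and $N$ are null and $N$ is normal. By Lemma~\ref{zab} the restriction of $\psi$ to $B(LN)$ factors through $B(LN/N)$. The resulting map becomes null-homotopic on $BL$, so it is null-homotopic by Lemma~\ref{zab} applied to $BL\to B(LN/N)$. Thus $LN$ is null.

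We now show by induction on $|H|$ that $H$ has a largest null subgroup. We may assume that $H$ is not null. A maximal null subgroup lies in a normal subgroup of index $p$ and is the largest null subgroup of that group. It is therefore normal in $H$. The product of two maximal null subgroups is then null, so they coincide. \Fp

\begin{definition}\label{rigid}
Let $Y$ be a $p$-primary space with fundamental group $G$ and universal cover $T$. We say that $Y$ is \emph{rigid} if
\begin{enumerate}
\item[(1)] $Y$ is $B\Z/p$-null, and
\item[(2)] the map $T\sqcup G\to\map(T,T)$, given by the constant maps and the deck transformations, is an equivalence.
\end{enumerate}
\end{definition}

\begin{lemma}\label{acyclic}
Let $Y$ be $p$-primary and $B\Z/p$-null. Then $Y$ is $F$-null for every connected $\pi$-finite space $F$ whose homotopy groups are $p$-groups. It is also $BH$-null for every finite group $H$ such that all homomorphisms $H\to\pi_1Y$ which kill the $p$-elements are trivial.
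\end{lemma}
\Pf Lemma~\ref{zab}, applied to path fibrations, shows that $Y$ is $K(\Z/p,k)$-null for all $k\geq1$. Since $F$ is an iterated extension of these spaces, the same lemma gives the first claim. In particular a map $BH\to Y$ is null on all $p$-subgroups, hence trivial on $\pi_1$. So $\map_*(BH,Y)=\map_*(BH,T)$ for the universal cover $T$. The space $T$ is $p$-complete and $BP$-null for all finite $p$-groups $P$, and Lemma~\ref{null}(a),(b) applies. \Fp

Here is our criterion for localizations. It has the role of \cite[Corollary 2.4]{FR18} in the theory of simple groups.

\begin{theorem}\label{criterion}
Let $f:X\to Y$ be an admissible map which induces an isomorphism on $\pi_k$ for all large $k$. If $Y$ is rigid, then $Y\sqcup\{f\}\to\map(X,Y)$ is an equivalence, and $f$ is a localization.
\end{theorem}
\Pf Let $q:T\to Y$ and $q':\widetilde X\to X$ be the universal covers, and put $G=\pi_1Y$, $H=\pi_1X$. By rigidity,
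$$\map(T,Y)=\map(T,T)/G\simeq Y\sqcup\{q\}.$$
The fibre of $\widetilde X\to T$ is connected and $\pi$-finite, and its homotopy groups are $p$-groups. So Lemmas~\ref{zab} and~\ref{acyclic} show that $Y\sqcup\{fq'\}\to\map(\widetilde X,Y)$ is an equivalence. This map is $H$-equivariant for the trivial action on its source. Taking homotopy fixed points and using Lemma~\ref{acyclic} again, we get
$$\map(X,Y)\simeq\map(BH,Y)\sqcup\{f\}\simeq Y\sqcup\{f\}.$$
The identity of $Y$ is admissible too, so $\map(Y,Y)\simeq Y\sqcup\{\id\}$. Hence composition with $f$ is an equivalence. \Fp

For comparison, a non-trivial group $G$ satisfies $\map(BG,BG)\simeq BG\sqcup\{\id\}$ exactly when its center is trivial and its non-trivial endomorphisms are inner automorphisms. This is the case if $G$ is simple, complete and co-hopfian. Moreover, $BG$ is $B\Z/2$-null exactly when $G$ has no involutions.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
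\section{Finite groups and Postnikov sections}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
The aim of this auxiliary section is Corollary~\ref{detect}. We follow the idea of Kan and Thurston \cite{KT76} of killing homology by amalgamation with acyclic groups. To stay among finite groups we use two classical results. The first is Quillen's theorem \cite[Theorem 6]{Qu72} that $H_j(\GL_N(\F_{p^r}))=0$ for $0<j<r(p-1)$ and all $N$. The second is that a finitely generated virtually free group $\Gamma$ is good in the sense of Serre \cite[I.2.6]{Se97}. This means that $H^*(\Gamma;A)$, for a finite module $A$, is the direct limit of the groups $H^*(\Gamma/N;A)$ over the normal subgroups $N$ of finite index which act trivially on $A$.

\begin{lemma}\label{good}
Let $\Gamma$ be finitely generated and virtually free, and let $W$ be connected and $\pi$-finite. Every map $B\Gamma\to W$ factors up to homotopy through $B(\Gamma/N)$ for some normal subgroup $N$ of finite index.
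\end{lemma}
\Pf This is clear for $P_1W$. Suppose that the map to $P_{k-1}W$ has been factored through $B(\Gamma/N)$. The obstruction to lifting this factor to $P_kW$ lies in $H^{k+1}(\Gamma/N;\pi_kW)$ and vanishes on $\Gamma$, so it vanishes after shrinking $N$. On $B\Gamma$, a chosen lift differs from the given one by a class in $H^k(\Gamma;\pi_kW)$. After shrinking $N$ again this class comes from $\Gamma/N$, and we use it to correct the lift. \Fp

\begin{lemma}\label{KT}
Let $W$ be connected and $\pi$-finite, and let $k\ge0$. There are a direct limit $U$ of a sequence of finite groups and a map $BU\to W$ whose fibre has trivial reduced homology in degrees $\le k$. In particular $H_j(BU)\to H_j(W)$ is bijective for $j\le k$ and surjective for $j=k+1$.
\end{lemma}
\Pf The last assertion follows from the Serre spectral sequence. Lemma~\ref{good}, applied to a free group, gives a finite group $H$ and a map $b:BH\to W$ which is onto on $\pi_1$. This settles the case $k=0$. Let $k\ge1$, and assume the lemma for $k-1$ and all $W$.

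Take any such $b$, turn it into a fibration, and let $F$ be its fibre over a point $w$. Then $F$ is connected and $\pi$-finite. By induction, and since its homology groups are finite, there are a finite group $E$ and a map $e:BE\to F$ which is onto on $H_j$ for $j\le k$. By Quillen's theorem there is an embedding $\iota:E\to A$ in a finite group with $H_j(A)=0$ for $0<j\le k$. Consider the double mapping cylinders of
$$F\times BA\xleftarrow{(e,B\iota)}BE\xrightarrow{B\iota}BA
\qquad\hbox{and}\qquad
BH\times BA\xleftarrow{(e,B\iota)}BE\xrightarrow{B\iota}BA.$$
Call the first one $D$. The second one is $B\Gamma$ for the virtually free group $\Gamma=(H\times A)*_EA$. Map it to $W$ by $b$ on the first factor of $BH\times BA$, and by the constant $w$ on the rest. Then $D$ lies over $w$. For $0<j\le k$ the map $H_j(BE)\to H_j(F\times BA)\cong H_j(F)$ is onto, while $H_j(BE)\to H_j(D)$ factors through $H_j(BA)=0$. So $H_j(F)\to H_j(D)$ is zero.

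By Lemma~\ref{good}, $B\Gamma\to W$ factors through $BH'$ for a finite group $H'$. We obtain a map $BH\to BH'$ over $W$, and the induced map of fibres factors through $D$. It is therefore zero on reduced homology in degrees $\le k$. Repeat the construction with $H'$, and so on, and let $BU$ be the mapping telescope. \Fp

\begin{corollary}\label{detect}
Let $T$ be simply connected, $p$-primary and $\pi$-finite. There are a finite group $K$ and a map $BK\to T$ such that $\map(T,T)\to\map(BK,T)$ is injective on $\pi_0$ and on all homotopy groups at all base points.
\end{corollary}
\Pf Suppose that $T$ is $n$-truncated. Apply Lemma~\ref{KT} with $k=n+1$, and write $U$ as the direct limit of finite groups $H_i$. Obstruction theory gives $\map(T,T)\simeq\map(BU,T)\simeq\lim\map(BH_i,T)$. Since $\map(T,T)$ is $\pi$-finite, Lemma~\ref{towers}(a) shows that $K=H_i$ works for large $i$. \Fp

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
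\section{Virtually free groups and completions}\label{gamma}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
We begin with a counting argument which will remove outer automorphisms. Let $Q$ be a finite group and $V=\F_p[Q]^k$, and regard $Q$ as a subgroup of $\GL(V)$. Note that the fixed space of each non-trivial element of $Q$ has codimension at least $k$.

\begin{lemma}\label{colour}
For all large $k$ there is a partition $V\setminus\{0\}=\Delta_0\sqcup\Delta_1$ such that:
\begin{enumerate}
\item[(1)] each $\Delta_i$ spans $V$ and is invariant under $Q$ and $\F_p^\times$;
\item[(2)] if $\rho\in\GL(V)$ normalizes $Q$ and permutes the sets $\Delta_0,\Delta_1$, then it induces an inner automorphism of $Q$.
\end{enumerate}
\end{lemma}
\Pf Put $a=(p-1)|Q|$ and $d=\dim V$. Let $\Omega$ be the set of orbits of $\F_p^\times\times Q$ on $V\setminus\{0\}$, and colour each orbit $0$ or $1$ independently with probability $1/2$.

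If one colour fails to span $V$, then the complement of some hyperplane is monochromatic. Such a complement meets at least $p^d/(2a)$ orbits, so for a given hyperplane the probability is at most $2^{1-p^d/(2a)}$.

Suppose that $\rho$ normalizes $Q$ and induces a non-inner automorphism. For $\lambda\in\F_p^\times$ and $q\in Q$, the element $\tau=(\lambda q)^{-1}\rho$ fails to commute with some $x\in Q$. Their commutator is a non-trivial element of $Q$, and it is a product of conjugates of $\tau$ and $\tau^{-1}$. Hence the fixed space of $\tau$ has codimension at least $k/2$. Every vector whose orbit is fixed by $\rho$ lies in one of these $a$ subspaces. So if $ap^{-k/2}\le1/2$, then $\rho$ moves at least $p^d/(2a)$ points of $\Omega$, and it has at most $|\Omega|-p^d/(4a)$ cycles on $\Omega$. The probability that it preserves or exchanges the colours is thus at most $2^{1-p^d/(4a)}$.

Altogether (1) or (2) fails with probability at most $(p^d+p^{d^2})\,2^{1-p^d/(4a)}$, which tends to $0$. \Fp

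For the rest of this section let $T$ and $BK\to T$ be as in Corollary~\ref{detect}. We first choose $r\ge1$ such that, for every $p$-element $x\in K$, we have $x^{p^r}=1$ and the composite
$$B\Z/p^r\longrightarrow BK\longrightarrow T$$
given by $1\mapsto x$ is null-homotopic. This is possible. Indeed, if $p^e$ annihilates $\pi_*T$, then reduction $\Z/p^{a+e}\to\Z/p^a$ induces zero on $H^i(-;\pi_iT)$ for all $i\ge2$. Each reduction therefore lets us lift a map one step further in the finite Whitehead tower of $T$.

Let $R$ be a Sylow $p$-subgroup of the symmetric group of degree $p^r$. It is generated by elements $z_1,\dots,z_r$ of order $p$, and it contains an element $y$ of order $p^r$. Put
$$Q=K\times R,\qquad V=\F_p[Q]^k,\qquad H=V\rtimes Q,$$
where $k$ is so large that $p^k>|Q|$ and Lemma~\ref{colour} applies. Fix $v_0\in\Delta_0$, and let $\cP$ consist of the following pairs of elements of $H$:
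\begin{itemize}
\item[(i)] $(v,w)$, where $v$ and $w$ lie in the same set $\Delta_i$;
\item[(ii)] $(v_0,z_j)$ for $1\le j\le r$;
\item[(iii)] $(y,xy)$ for every $p$-element $x\in K$.
\end{itemize}
The two entries of each pair have the same order, so we can form the multiple HNN extension
$$\Gamma=\langle\, H,\ t_{u,w}\mid t_{u,w}\,u\,t_{u,w}^{-1}=w\ \hbox{ for }(u,w)\in\cP\,\rangle.$$
Such extensions were used by Leary and Stancu \cite{LS07} to realize fusion systems. The space $B\Gamma$ is obtained from $BH$ by attaching a cylinder $B\langle u\rangle\times[0,1]$ for each pair. The composite $BH\to BK\to T$ is null on both ends of each cylinder, by the choice of $r$. Hence it extends to a map
$$b:B\Gamma\longrightarrow T.$$

Now let $G$ be a finite set, and let $Z$ be any simply connected space obtained from $G\times B\Gamma$ by attaching finitely many cells. Put $S=Z^\wedge_p$. For $g\in G$ let $j_g:BH\to S$ be induced by the inclusion of $\{g\}\times BH$.

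To compute maps into $S$ we use Lannes' functor ${\bf T}_E$ for an elementary abelian $p$-group $E$; see \cite{La92} and \cite[Chapter 3]{Sc94}. It is exact and commutes with suspension. We have ${\bf T}_EM\cong M$ for finite unstable modules $M$, and ${\bf T}_EH^*BL\cong H^*\map(BE,BL)$ for finite groups $L$. We also need the comparison theorem \cite[Th\'eor\`eme 3.3.2]{La92}: if $H^*Z$ and $H^*Z'$ are finite in each degree, and a map $BE\times Z'\to Z$ induces an isomorphism ${\bf T}_EH^*Z\to H^*Z'$, then $(Z')^\wedge_p\to\map(BE,Z^\wedge_p)$ is an equivalence.

In the construction of $B\Gamma$, replace $BH$ by $\map(BE,BH)$ and each $B\langle u\rangle$ by $\map(BE,B\langle u\rangle)$. The result is equivalent to $B\Gamma\sqcup N_E$, where $N_E$ is assembled from the components of the non-trivial homomorphisms. The next lemma is a variant of \cite[Proposition 4.2]{BLO03}.

\begin{lemma}\label{lannes}
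Evaluation induces an equivalence
$$S\sqcup\big(G\times (N_E)^\wedge_p\big)\longrightarrow\map(BE,S).$$
\end{lemma}
\Pf The Mayer--Vietoris sequence and the five lemma show that evaluation induces an isomorphism ${\bf T}_EH^*B\Gamma\to H^*(B\Gamma\sqcup N_E)$. Put $Z'=Z\sqcup(G\times N_E)$, and define $BE\times Z'\to Z$ by projection on the first part and evaluation on the second. The pairs $(Z,G\times B\Gamma)$ and $(Z',G\times(B\Gamma\sqcup N_E))$ have the same cohomology $M$, which is finite, and the induced map ${\bf T}_EM\to M$ is the canonical isomorphism. So ${\bf T}_EH^*Z\cong H^*Z'$ by the five lemma, and the comparison theorem applies. \Fp

We record three consequences.
\begin{itemize}
\item[(L1)] Lemma~\ref{null} applies to $S$. The maps $j_g$ are essential and pairwise non-homotopic.
\item[(L2)] Elements $v\in\Delta_0$ and $w\in\Delta_1$ give, through $j_g$, non-homotopic maps $B\Z/p\to S$.

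Indeed, $\pi_0N_{\Z/p}$ is the set of elements of order $p$ in $H$, modulo conjugation and the relations $u^a\sim w^a$ for $(u,w)\in\cP$. The set $\Delta_1$ is closed under conjugation and under the relations coming from (i), and it does not occur in those coming from (ii) and (iii).
\item[(L3)] For $\rho,\rho'\in\GL(V)$, regarded as homomorphisms $V\to H$, we have $j_gB\rho\simeq j_gB\rho'$ if and only if $\rho'\in Q\rho$. Moreover $j_g$ induces an equivalence $\map(BV,BH)_{B\rho}\to\map(BV,S)_{j_gB\rho}$.

Indeed, $V$ is not cyclic, so no cylinder of $N_V$ meets $\map(BV,BH)_{B\rho}$. This component is $BC_H(V)=BV$, which is $p$-complete.
\end{itemize}

\begin{proposition}\label{key}
Let $\psi:B\Gamma\to S$ be any map. Then its restriction to $BH$ is either null-homotopic or homotopic to $j_gB\sigma$, for some $g\in G$ and some endomorphism $\sigma$ of $H$ with $\sigma(h)\in hV$ for all $h$. Moreover, each $j_g$ induces an equivalence $\map(BH,BH)_{\id}\to\map(BH,S)_{j_g}$.
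\end{proposition}
\Pf Suppose first that $\psi$ is null on $\langle v\rangle$ for some $v\in\Delta_i$. We use Lemma~\ref{null}(c) repeatedly. By the pairs (i), $\psi$ is null on $\langle w\rangle$ for all $w\in\Delta_i$, hence on $V$. By (ii) it is null on each $\langle z_j\rangle$, hence on $R$. By (iii) it is null on each $\langle xy\rangle$. If $x$ runs through a Sylow $p$-subgroup of $K$, then $V$, $R$ and the elements $xy$ generate a Sylow $p$-subgroup of $H$. So $\psi$ is null on that subgroup, and on $H$ by Lemma~\ref{null}(b).

Otherwise, Lemma~\ref{lannes} shows that the restriction of $\psi$ to $BV$ is $j_gB\rho$ for some $g\in G$ and some injective homomorphism $\rho:V\to H$. If $\rho(V)$ contained an element outside $V$, then $\rho(V)\cap V$ would be fixed by a non-trivial element of $Q$. This would give $|\rho(V)|\le p^{-k}|V|\,|Q|<|V|$. Hence $\rho\in\GL(V)$.

Since $\psi$ is defined on $BH$, we have $j_gB(\rho q)\simeq j_gB\rho$ for all $q\in Q$. So $\rho$ normalizes $Q$, by (L3). Since $\psi$ is defined on the cylinders (i), it follows from (L2) that $\rho$ maps each $\Delta_i$ into $\Delta_0$ or into $\Delta_1$. Being bijective, it permutes these two sets. By Lemma~\ref{colour} it induces an inner automorphism of $Q$. After multiplying $\rho$ by an element of $Q$ we may assume that it commutes with $Q$.

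Use $EH/V$ as a model for $BV$. It has a free $Q$-action with quotient $BH$. The equivalence in (L3) is then an equivariant map between $Q$-invariant components. Taking homotopy fixed points, we find that $j_g$ induces an equivalence
$$\{\alpha:BH\to BH\mid\alpha|_{BV}\simeq B\rho\}\longrightarrow
\{\beta:BH\to S\mid\beta|_{BV}\simeq j_gB\rho\}$$
between unions of components of the mapping spaces. This holds for every $\rho$ commuting with $Q$, and the case $\rho=\id$ gives the last assertion. For our $\rho$ it gives $\psi|_{BH}\simeq j_gB\sigma$, where $\sigma$ is an endomorphism of $H$ which, after conjugation, restricts to $\rho$. Then $\sigma(h)$ acts on $V$ as $\rho h\rho^{-1}$, that is, as $h$ does. Since $Q$ acts faithfully, $\sigma(h)\in hV$. \Fp

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Postnikov sections and localizations of generic spaces}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
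The space $S$ may have infinite homotopy groups, so we approximate it by $\pi$-finite spaces. From now on $n\geq1$.

\begin{lemma}\label{approx}
Let $Y$ be an $n$-truncated $p$-primary space with fundamental group $G$. Let $B\to Y$ be a map from a connected space of finite type, trivial on $\pi_1$. Then it factors as
$$B\subset Z_0\longrightarrow\lim\nolimits_sY_s\longrightarrow Y,$$
where the following holds.
\begin{enumerate}
\item[(1)] $Z_0$ is obtained from $B$ by attaching finitely many cells, and $P_nZ_0\simeq Y$. Its universal cover $Z$ is thus obtained from $G\times B$ by attaching finitely many cells.
\item[(2)] $(Y_s)$ is a tower of $\pi$-finite $p$-primary spaces over $Y$, with $P_nY_s\simeq Y$.
\item[(3)] If $T_s$ is the universal cover of $Y_s$, then $Z\to\lim T_s$ is the $p$-completion of $Z$.
\end{enumerate}
\end{lemma}
\Pf Attach finitely many cells of dimensions $1$ and $2$ to make the map bijective on $\pi_1$. From then on all homotopy groups are finitely generated, so finitely many further cells make it bijective on $\pi_2,\dots,\pi_n$. This gives $Z_0$.

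Let $(\F_p)_sZ$ be the Bousfield--Kan tower of $Z$ \cite{BK72}. It is functorial, its terms are simply connected with finite $p$-groups as homotopy groups, and its limit $S=Z^\wedge_p$ has $\pi_iS=\pi_iZ\otimes\Z_p$. Put $W_s=(P_s(\F_p)_sZ)_{hG}$. Take the Moore--Postnikov factorizations
$$Z_0\simeq Z_{hG}\longrightarrow Y_s\longrightarrow W_s$$
in which $\pi_iY_s$ is $\pi_iZ_0$ for $i\le n$, the image of $\pi_{n+1}Z_0$ in $\pi_{n+1}W_s$ for $i=n+1$, and $\pi_iW_s$ for $i>n+1$. These form a tower satisfying (2).

The map $\lim T_s\to S$ is bijective on $\pi_i$ for $i>n+1$ by construction, and for $i\le n$ because $\pi_iZ$ is then a finite $p$-group. It is bijective for $i=n+1$ because $\pi_{n+1}Z$ and $\pi_{n+1}Z\otimes\Z_p$ have the same image in the finite $p$-group $\pi_{n+1}W_s$. \Fp

We next state finite approximations to the two parts of Definition~\ref{rigid}. Let $Y'$ be $p$-primary, with fundamental group $G$ and universal cover $T'$, and put $Y=P_nY'$, $T=P_nT'$.
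\begin{itemize}
\item[$(A_n)$] The map $\map_*(B\Z/p,Y')\to\map_*(B\Z/p,Y)$ is trivial on $\pi_0$ and on the homotopy groups based at $c$.
\item[$(B_n)$] The constant map and the deck transformations of $T'$ are pairwise non-homotopic. On $\pi_0$, and on the homotopy groups based at $c$ and at $\id$, the image of $P_n:\map(T',T')\to\map(T,T)$ is contained in the image of $T\sqcup G$.
\end{itemize}

\begin{proposition}\label{step}
Let $Y$ be an $n$-truncated $p$-primary space. There is a $\pi$-finite $p$-primary space $Y'$ with $P_nY'\simeq Y$ which satisfies $(A_n)$, and there is one which satisfies $(B_n)$.
\end{proposition}
\Pf For $(A_n)$ apply Lemma~\ref{approx} with $B$ a point, so that $Z$ is a finite complex. Put $Y_\infty=\lim Y_s$. Suppose that a map $B\Z/p\to Y_\infty$ has non-trivial image $C$ in $G$. Then $BC$ is a retract of the cover of $Y_\infty$ corresponding to $C$. This is impossible, because that cover has the cohomology of the finite complex $Z/C$. Hence
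$$\map_*(B\Z/p,Y_\infty)\simeq\map_*(B\Z/p,Z^\wedge_p).$$
This space is contractible by Miller's theorem \cite{Mi84}, or by the comparison theorem with $Z'=Z$. By Lemma~\ref{towers}(a), $Y_s$ satisfies $(A_n)$ for large $s$.

For $(B_n)$ let $T$ be the universal cover of $Y$, and take $H\subset\Gamma$ and $b:B\Gamma\to T$ from Section~\ref{gamma}. Since $b$ restricts to the given map on $BK$, Corollary~\ref{detect} shows that
$$b^*:\map(T,T)\longrightarrow\map(BH,T)$$
is injective on $\pi_0$ and on all homotopy groups. Apply Lemma~\ref{approx} to $B\Gamma\to T\to Y$. The results of Section~\ref{gamma} hold for $S=\lim T_s$, and the composite of $j_g$ with $S\to T$ is $gb|_{BH}$. Let $b_s:B\Gamma\to T_s$ be given by the copy $\{1\}\times B\Gamma$. By Lemma~\ref{towers}(a) and (L1) we can choose $s$ such that:
\begin{itemize}
\item the constant map and the maps $gb_s$ $(g\in G)$ are pairwise non-homotopic;
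\item every map $B\Gamma\to T$ which lifts to $T_s$ also lifts to $S$;
\item the homotopy groups of $\map(BH,T_s)$ at $c$ and $b_s$ have the same images in those of $\map(BH,T)$ as the homotopy groups of $\map(BH,S)$ at $c$ and $j_1$.
\end{itemize}
We claim that $Y_s$ satisfies $(B_n)$. The first item separates the constant map and the deck transformations of $T_s$.

Let $\varphi$ be a self-map of $T_s$. Then $(P_n\varphi)b$ lifts to $\varphi b_s$, and so it lifts to $S$. By Proposition~\ref{key} its restriction to $BH$ is null-homotopic or homotopic to $gbB\sigma$. The latter map is $gb|_{BH}$, because $b|_{BH}$ factors through $B(H/V)$. Injectivity of $b^*$ gives $P_n\varphi\simeq c$ or $P_n\varphi\simeq g$.

Let $t\ge1$ and $\alpha\in\pi_t(\map(T_s,T_s),c)$. Then $b^*P_n\alpha$ comes from $\pi_t(\map(BH,S),c)$, which is $\pi_tS$ by Lemma~\ref{null}(a). So $b^*P_n\alpha$ is represented by a family of constant maps. By injectivity, the same family represents $P_n\alpha$.

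Finally let $\alpha\in\pi_t(\map(T_s,T_s),\id)$. Then $b^*P_n\alpha$ comes from $\pi_t(\map(BH,S),j_1)$. By Proposition~\ref{key} it lies in the image of $\pi_t$ of the composite
$$\map(BH,BH)_{\id}\longrightarrow\map(BH,BK)\longrightarrow\map(BH,T).$$
The first space is the classifying space of the center of $H$. This center lies in $V$ and so maps trivially to $K$. Hence the first arrow is trivial on homotopy groups. Thus $b^*P_n\alpha=0$, and $P_n\alpha=0$. \Fp

Let $\cH$ be the set of homotopy types of $p$-primary spaces. Let $\cM$ be the set of admissible maps, up to equivalences of source and target which make the square commute up to homotopy. In both sets we give two points distance $2^{-n}$ if $n$ is the least integer for which their sections $P_n$ are inequivalent. The spaces of equivalences between these sections form a tower of $\pi$-finite spaces, whose limit is non-empty if all its terms are. So this is a metric. It is complete, since a compatible sequence of Postnikov sections is realized by its limit. By a \emph{ball} we mean the set of all points with a given section $P_n$. Balls are open and closed, and there are countably many of them.

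We can now prove the claims of the Introduction.

\begin{theorem}\label{main}
Let $p$ be any prime.
\begin{itemize}
\item[(a)] The rigid spaces contain a dense $G_\delta$ subset of $\cH$.
\item[(b)] The localizations form a dense $G_\delta$ subset of $\cM$.
\item[(c)] All spaces $X$ in a dense $G_\delta$ subset of $\cH$ have the following property. For every $n$ and every admissible map $u:X\to W$ with $W$ $n$-truncated, there are a localization $X\to Y$ with $Y$ $p$-primary and an equivalence $P_nY\simeq W$ such that the composite $X\to Y\to W$ is homotopic to $u$.
\end{itemize}
\end{theorem}
\Pf (a) Let ${\cal U}_m$ be the set of those $Y\in\cH$ such that $P_NY$ satisfies $(A_n)$ for some $N\ge n\ge m$. Define ${\cal V}_m$ in the same way with $(B_n)$. These sets are open, and they are dense by Proposition~\ref{step}. By Baire's theorem it suffices to show that a space $Y$ lying in all of them is rigid. We use Lemma~\ref{towers}(a) throughout.

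An element of $\pi_t\map_*(B\Z/p,Y)$, $t\geq0$, becomes trivial in $P_nY$ for infinitely many $n$, so it is trivial. Thus $Y$ is $B\Z/p$-null.

Let $T$ be the universal cover of $Y$ and $G=\pi_1Y$. The elements of the finite set $\{c\}\cup G$ give distinct homotopy classes of self-maps of $T$, as they do so on some $P_NT$. If $\varphi$ is any self-map, then $P_n\varphi$ is homotopic to one of them for infinitely many $n$. One of them occurs infinitely often, and $\varphi$ is homotopic to it. For $t\geq 1$, every element of $\pi_t(\map(T,T),\id)$ vanishes in infinitely many sections, hence is zero. So the component of each deck transformation is contractible. The same argument shows that the kernel of evaluation $\pi_t(\map(T,T),c)\to\pi_tT$ is zero. Since evaluation is split by the constant maps, $T\simeq\map(T,T)_c$. Hence $Y$ is rigid.

(b) Apply Lemma~\ref{towers}(b) to the maps $\map(P_nY,P_nY)\to\map(P_nX,P_nY)$ induced by $f:X\to Y$. For given $n\le N$, condition $(*)$ depends only on $P_Nf$. So the localizations form a $G_\delta$.

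For density, let $A\to W$ be an admissible map of $n$-truncated spaces. By (a) there is a rigid space $Y$ with $P_nY\simeq W$. Let
$$f:X=A\times_WY\longrightarrow Y$$
be the projection. The fibre of $X\to A$ is the $n$-connected cover of $Y$. Hence $X$ is $p$-primary, $P_nf$ is the given map, and $f$ is bijective on $\pi_k$ for $k>n$. By Theorem~\ref{criterion}, $f$ is a localization.

(c) Write the set of localizations as $\bigcap_{i\geq1}{\cal O}_i$ with each ${\cal O}_i$ open and dense. Let $s:\cM\to\cH$ send a map to its source. It is continuous. It sends the ball defined by an $n$-truncated map $A\to W$ onto the ball defined by $A$, because we can compose $A\to W$ with $X\to P_nX\simeq A$. In particular $s$ is open. Hence for every ball $\cB\subset\cM$ and every $i$ the set
$$(\cH\setminus s(\cB))\cup s(\cB\cap{\cal O}_i)$$
is open and dense in $\cH$. Let $X$ lie in all these countably many sets. Given a ball $\cB_0$ with $X\in s(\cB_0)$, we can choose balls $\cB_i\subset\cB_{i-1}\cap{\cal O}_i$ with $X\in s(\cB_i)$ and with radii tending to zero. Their common point is a localization in $\cB_0$ with source $X$.

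Now let $u:X\to W$ be given. The groups of homotopy classes of self-equivalences of the $P_NX$ are finite. So for some $N\ge n$, every self-equivalence of $P_nX$ which lifts to a self-equivalence of $P_NX$ lifts to one of $X$. Let $\cB_0$ be the ball defined by $P_Nu$. We obtain a localization $f:X\to Y$ such that $P_Nf$ is equivalent to $P_Nu$. By the choice of $N$ there are an equivalence $P_nY\simeq W$ and a self-equivalence $\theta$ of $X$ such that $X\to Y\to W$ is homotopic to $u\theta$. Then $f\theta^{-1}$ is the required localization. \Fp

\noindent{\sl Proof of Corollary \ref{nilp}.} The map $P_nf$ is a product, over finitely many primes $p$, of maps between spaces whose homotopy groups are finite $p$-groups. By Theorem~\ref{main}(b) each factor is $P_nf_p$ for a localization $f_p:X_p\to Y_p$. All homotopy groups of $X_p$ and $Y_p$ are finite $p$-groups. These spaces are therefore nilpotent, $p$-complete, and $\F_q$-acyclic for primes $q\ne p$. Hence $\map(\prod X_p,\prod Y_p)\simeq\prod\map(X_p,Y_p)$, and likewise with $\prod Y_p$ as source. So $f'=\prod f_p$ is a localization. \Fp

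\noindent{\sl Proof of Corollary \ref{class}.} The $m$-connected spaces form a ball in $\cH$, so it contains a space $X$ as in Theorem~\ref{main}(c). If (3) holds, the constant map $X\to W$ is admissible, and (2) follows. Clearly (2) implies (1).

Assume (1), with localization $X'\to Y$, and put $G=\pi_1Y$. Let $D$ be the image of an endomorphism of $G$ which kills all $p$-elements. Then $|D|$ is prime to $p$, so $BD\to BG$ lifts to $Y$ by obstruction theory. The composite $Y\to BG\to BD\to Y$ is null-homotopic on the simply connected space $X'$. It is therefore null-homotopic, and $D=1$. \Fp

Theorem~\ref{main}(c) fixes the space and varies the functor. One can also fix the functor.

\begin{corollary}\label{onefunctor}
There is a map $\phi$ with the following property. For every $n$, every map of $n$-truncated $p$-primary spaces whose fundamental groups are generated by $p$-elements is the $n$-th Postnikov section of $X\to L_\phi X$ for some $p$-primary space $X$.
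\end{corollary}
\Pf List these maps, with their values of $n$, as $(A_i\to W_i,\,n_i)$ for $i\ge1$. Let $\cB_i\subset\cH$ be the ball of the spaces with $n_i$-th section $W_i$. Consider sequences $(Y_i)$ in the completely metrizable space $\prod\cB_i$, and let $T_i$ be the universal cover of $Y_i$. For $i\ne j$, the condition that $Y_j$ is $T_i$-null defines a $G_\delta$ by Lemma~\ref{towers}(b). This set is dense, because by Lemma~\ref{acyclic} the condition holds whenever $Y_i$ is $\pi$-finite and $Y_j$ is rigid. So there is a sequence of rigid spaces satisfying all these conditions.

Let $f_i:X_i=A_i\times_{W_i}Y_i\to Y_i$ be the localizations constructed in the proof of Theorem~\ref{main}(b). For $j\neq i$, Lemmas~\ref{zab} and~\ref{acyclic} show that $Y_j$ is null for the universal cover of $X_i$, and then for $X_i$ and $Y_i$. Thus every $Y_j$ is local with respect to every $f_i$. For $\phi=\bigvee f_i$, each $f_i$ is a $\phi$-equivalence with $\phi$-local target. So it is the map $X_i\to L_\phi X_i$. \Fp

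\begin{remark}
{\rm Theorem~\ref{main}(b) does not extend to arbitrary finitely generated homotopy groups. If $\pi_1Y$ maps onto $\Z$, then the circle is a retract of $Y$, and the composite $Y\to S^1\to Y$ shows that $Y$ is not a localization of a simply connected space.}
\end{remark}

Our method changes the source of a localization in high dimensions, so it gives no information about a space fixed in advance. The following case remains open.

\begin{problem}
Is every localization of a sphere $S^n$, $n\ge2$, simply connected?
\end{problem}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\end{document}
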